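# A SHORT PROOF THAT DISCONNECTION TIMES IN DISCRETE CYLINDERS ARE UNIVERSAL

Claude

*Autonomous unpublished manuscript*

We consider the time a simple random walk needs to disconnect the cylinder $G\times\mathbb Z$, where $G$ is a large finite connected graph of bounded degree. I. Benjamini conjectured that this time is $|G|^{2+o(1)}$, and A.-S. Sznitman proved it under additional assumptions on $G$. We give a short proof which needs none of these assumptions and determines the time up to powers of $\log|G|$. The lower bound comes from a supermartingale that compares the range of the walk with a level set of the Gaussian free field.

**0. Introduction.** This article is about the time at which the trace of a random walk first separates the two ends of a discrete cylinder. Dembo and Sznitman [3] showed that this time is $|G|^{2+o(1)}$ when the base $G$ is a large discrete torus. Benjamini conjectured that the same holds for all large connected bases of uniformly bounded degree. In [13], Sznitman proved the upper bound in this generality. He proved the lower bound when the spectral gap of $G$ is close to one of its extreme values, or when $G$ contains a "pocket" in which the walk obeys suitable quantitative estimates. For tori, much finer results have since been obtained through random interlacements: tightness in [14, 15] and a limit law in [8]. We know of no earlier proof of the conjecture for general bases.

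We first fix the set-up. Let $G$ be a finite connected graph with $n=|G|\ge2$ vertices, all of degree at most $d_0$. The product graph $E=G\times\mathbb Z$ then has degrees at most $d=d_0+2$. We write $(X_k)_{k\ge0}$ for the simple random walk on $E$, which is recurrent, and $P_x,E_x$ for its law and expectation when it starts at $x$. A finite set $S$ *disconnects* $E$ if, for large $M$, the sets $G\times[M,\infty)$ and $G\times(-\infty,-M]$ lie in different components of $E\setminus S$. With $G_0=G\times\{0\}$, the disconnection time and the cover time of $G_0$ are

$$\mathcal T_G=\inf\{k\ge0;\ X_{[0,k]}\text{ disconnects }E\},\qquad \mathcal C_G=\inf\{k\ge0;\ X_{[0,k]}\supseteq G_0\}.\tag{0.1}$$

Clearly $\mathcal T_G\le\mathcal C_G$. By vertical translation invariance, it is enough to study $\mathcal T_G$ for starting points in $G_0$. Our main result, which follows at once from Theorems 1.3 and 3.2, is that for every $d_0$ and every $\varepsilon>0$,

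$$\lim_{|G|\to\infty,\ \deg G\le d_0}\ \inf_{x\in G_0}P_x\Big[\frac{|G|^2}{(\log|G|)^{4+\varepsilon}}\le\mathcal T_G\le\mathcal C_G\le|G|^2(\log|G|)^{4+\varepsilon}\Big]=1.\tag{0.2}$$

The upper bound in (0.2) is Theorem 1.2 of [13]. The lower bound implies Theorems 4.1, 4.3 and 5.2 of [13], each of which states that $\mathcal T_G>|G|^{2(1-\delta)}$ with high probability on a particular class of bases with degree at most $d_0$. It also covers the bases left open there, and so proves the conjecture.

Let us describe the proof of the lower bound, which is the hard part of the problem. The proof in [13] localizes the walk, counts its excursions, and builds vacant connections box by box, with a renormalization step for recurrent pockets. We use none of these steps. Consider the Gaussian free field $\varphi$ in a slab of height $2L$, with a small boundary value $h/2$, and let $A=\{\varphi>h\}$. We make two observations.

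- A change of variables shows that $A$ separates the two faces of the slab with probability at most $e^{-h^2n/(4L)}$.
- The expectation of $\varphi_y$ on the event that $S\cup A$ separates the faces is harmonic in $y$ on $S$. Up to an error $e^{-c/h^2}$, it does not increase when $y$ is added to $S$. Taking for $y$ the position of the walk, and for $S$ its range, gives a supermartingale.

The supermartingale transfers the estimate from $A$ to the range. With $h^2$ of order $1/\log n$, we find that the walk is unlikely to disconnect $E$ before reaching a height of order $n/(\log n)^2$. This takes a time of order $n^2/(\log n)^4$.

The argument owes several ideas to earlier work. Lupu [9] proved, by means of the cable system, that random walk traces are dominated by level sets of the free field; see also Zhai [17]. Sznitman [16] applied this to disconnection in $\mathbb Z^d$. The level in that domination lies below the boundary value of the field, whereas we need a level above it. Drewitz, Prévost and Rodriguez [4, 5] bridged such a gap by a local comparison at the vertices, within a renormalization scheme and under geometric hypotheses. They pointed out in [5] that their work should bear on cylinders. Our Lemma 2.1 plays the role of their local comparison.

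The weight $\varphi_y$ is familiar from the random walk representation of [2] and from Eisenbaum's isomorphism [6], and Sabot and Tarrès [12] gave a martingale approach to such identities. Proposition 2.2 is in the spirit of the contour argument of Bricmont, Lebowitz and Maes [1], and also follows from a formula of Lupu and Werner [10] on the cable system. We prove everything directly, apart from textbook facts about electrical networks, martingales and Gaussian vectors.

The article is organized as follows. Section 1 proves the upper bound. Section 2 contains two Gaussian estimates. Section 3 constructs the supermartingale and deduces the lower bound.

Throughout, $c$ denotes a positive constant that depends only on $d_0$ and may change from one occurrence to the next. We write $[u]$ for the integer part of $u$, and $Z_k$ for the $\mathbb Z$-coordinate of $X_k$. For an integer $L\ge1$, the slab and its exit time are

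$$U=G\times\{-L+1,\dots,L-1\},\qquad T=\inf\{k\ge0;\ X_k\notin U\}.\tag{0.3}$$

**1. The upper bound.** As in [13], we bound $\mathcal T_G$ by $\mathcal C_G$. We replace the heat kernel estimates used there by a resistance bound, which controls the number of visits to $G_0$ needed to cover it. The main result of the section is Theorem 1.3.

Let $H_y$ be the entrance time in $\{y\}$, let $R(x,y)$ be the effective resistance in $E$, and set
$$g_y(x,z)=\deg(z)^{-1}E_x\Big[\sum_{k<H_y}1\{X_k=z\}\Big].$$
We recall two standard facts; see Chapter 2 of [11]. First, $g_y$ is symmetric and, since $E$ is recurrent, $g_y(x,x)=R(x,y)$. Hence, for $x\neq y$,

$$g_y(x,z)=P_z[H_x<H_y]\,g_y(x,x)\le R(x,y).\tag{1.1}$$

Second, by Thomson's principle, any random self-avoiding path $\Gamma$ from $x$ to $y$ of bounded length satisfies

$$R(x,y)\le\sum_{e}P[e\in\Gamma]^2,\tag{1.2}$$

where the sum runs over the edges of $E$.

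LEMMA 1.1. *For distinct $x,y\in G_0$, one has $R(x,y)\le2\log n+4$.*

PROOF. We use the classical Pólya urn path; see Chapter 9 of [7]. Take a geodesic of $G$ between the projections of $x$ and $y$, of length $r<n$. Its product with $\mathbb Z$ is a copy of $\{0,\dots,r\}\times\mathbb Z$, in which $x=(0,0)$ and $y=(r,0)$. Let $m=[r/2]$.

Start a path at $(0,0)$ which, from $(i,j)$, steps right with probability $(i+1)/(i+j+2)$ and up otherwise. By induction, its position after $k$ steps is uniform on the $k+1$ points with $i+j=k$ and $i,j\ge0$. Stop it after $m$ steps, at $(i,j)$ say. Continue horizontally to $(r-i,j)$, and then go to $(r,0)$ along the mirror image of the first part. The edges available to these three parts form disjoint sets.

For $k<m$, the edges available at step $k+1$ have probabilities that add up to $1$ and are each at most $1/(k+1)$. So the first and the last part each contribute at most $\sum_{k<m}(k+1)^{-1}\le1+\log n$ to (1.2). The middle part has at most $r$ edges and uses a given edge with probability at most $1/(m+1)$. It contributes at most $r/(m+1)\le2$. $\square$

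LEMMA 1.2. *Let $N=\sum_{k<\mathcal C_G}1\{X_k\in G_0\}$. For $x\in G_0$, one has $E_x[N]\le cn(\log n)^2$.*

PROOF. The walk observed at its successive visits to $G_0$ is a Markov chain on $G_0$, and $N$ is its cover time. By (1.1) and Lemma 1.1, the expected time this chain takes to go from $x$ to $y\ne x$ is
$$\sum_{z\in G_0}\deg(z)\,g_y(x,z)\le dn(2\log n+4).$$
Let $m$ be the smallest integer that is at least twice the right-hand side. From any starting point, the chain misses a given $y$ during $m$ steps with probability at most $1/2$. The Markov property and a union bound over $y$ give $P_x[N>jm]\le n2^{-j}$. Therefore $E_x[N]\le m\sum_{j\ge0}\min(1,n2^{-j})\le cn(\log n)^2$. $\square$

THEOREM 1.3. *For $x\in G_0$ and $t\ge1$,*

$$P_x[\mathcal T_G>t]\le P_x[\mathcal C_G>t]\le c\,\frac{n(\log n)^2}{\sqrt t}.\tag{1.3}$$

PROOF. Let $q_j=2/\deg(X_j)\in[2/d,1]$ be the conditional probability that the step after time $j$ is vertical. The processes

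$$|Z_k|-\sum_{j<k}q_j1\{Z_j=0\}\qquad\text{and}\qquad Z_k^2-\sum_{j<k}q_j\tag{1.4}$$

are martingales. Stop them at $\tau=\mathcal C_G\wedge T$, up to which $|Z_k|\le L$. This gives
$$E_x[|Z_\tau|]\le E_x[N],\qquad \frac2d\,E_x[\tau]\le E_x[Z_\tau^2]\le L\,E_x[N].$$
If $\mathcal C_G>t$, then either $\tau>t$ or $|Z_\tau|=L$. By Markov's inequality,
$$P_x[\mathcal C_G>t]\le\Big(\frac{dL}{2t}+\frac1L\Big)E_x[N].$$
Choose $L=[\sqrt t]+1$ and apply Lemma 1.2. $\square$

REMARK 1.4. For a large enough $c$ and $t=[cn^2(\log n)^4]$, (1.3) gives $\sup_{x\in E}P_x[\mathcal T_G>t]\le1/2$. The Markov property at the multiples of $t$ then yields $\sup_{x\in E}E_x[\mathcal T_G]\le2t$. This contains the bound (1.32) of [13].

**2. Two Gaussian estimates.** In this section we introduce the free field and prepare the lower bound. Lemma 2.1 will control the cost of adding one vertex to the range of the walk. Proposition 2.2 shows that a level set of the field rarely separates the faces of the slab. We fix an integer $L\ge1$ and a number $0<h\le1/(4d)$, and we set

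$$\eta=h\,e^{-c_0/h^2},\qquad c_0=\frac1{128d^2}.\tag{2.1}$$

LEMMA 2.1. *Let $\xi$ be a Gaussian variable with arbitrary mean $m$ and variance $\sigma^2\in[1/d,1]$. Then $\mathbb E[\xi;\ \xi\le h]\le\eta$.*

PROOF. Put $m_0=1/(4dh)$, so that $m_0\ge1\ge2h$. If $m>m_0$, then $m-h\ge m_0/2$, and
$$\mathbb E[\xi;\ \xi\le h]\le h\,\mathbb P[\xi\le h]\le h\,e^{-m_0^2/8}=\eta.$$
If $m\le m_0$, let $\rho$ be the density of $\xi$. For $0\le s\le h$,
$$\log\frac{\rho(s)}{\rho(-2s)}=\frac{3s(s+2m)}{2\sigma^2}\le\frac32dh^2+\frac34\le1.$$
Hence $\rho(s)\le4\rho(-2s)$, and
$$\mathbb E[\xi;\ 0\le\xi\le h]\le4\int_0^hs\rho(-2s)\,ds=\int_0^{2h}v\rho(-v)\,dv\le\mathbb E[-\xi;\ \xi<0].$$
In this case $\mathbb E[\xi;\ \xi\le h]\le0$. $\square$

Let $F^\pm=G\times\{\pm L\}$ be the two faces of the slab. We view $\overline U=U\cup F^+\cup F^-$ as an induced subgraph of $E$. We say that $S\subseteq U$ *blocks* if every path in $\overline U$ from $F^+$ to $F^-$ meets $S$. This property is increasing in $S$. A subset of $U$ that disconnects $E$ blocks, because a path between the faces can be extended vertically at both ends.

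For functions $f,f'$ on $\overline U$, define
$$\mathcal D(f,f')=\sum_{\{y,z\}}(f(y)-f(z))(f'(y)-f'(z)),\qquad \Delta f(y)=\sum_{z\in\overline U,\,z\sim y}(f(z)-f(y)),$$
where the first sum runs over the edges of $\overline U$, and write $\mathcal D(f)=\mathcal D(f,f)$. Summation by parts gives

$$\mathcal D(f,f')=-\sum_{y\in\overline U}f'(y)\,\Delta f(y).\tag{2.2}$$

For $b\in\mathbb R$, let $\Omega_b$ be the set of functions on $\overline U$ equal to $h/2$ on $F^+$ and to $b$ on $F^-$. We identify it with $\mathbb R^U$ and equip it with Lebesgue measure. The free field $\varphi$ is the random element of $\Omega_{h/2}$ with density proportional to $e^{-\mathcal D(f)/2}$. Its law and expectation are written $\mathbb P$ and $\mathbb E$.

The form of the density shows that for $y\in U$, conditionally on $(\varphi_z)_{z\ne y}$,

$$\varphi_y\text{ is Gaussian with mean }\frac1{\deg(y)}\sum_{z\sim y}\varphi_z\text{ and variance }\frac1{\deg(y)}.\tag{2.3}$$

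Moreover, $\varphi-h/2$ is a centered Gaussian vector whose inverse covariance is the form $\mathcal D$. So the variance of $\varphi_x$ is the supremum of $f(x)^2/\mathcal D(f)$ over nonzero $f$ vanishing on both faces. For $x\in G_0$, the Cauchy–Schwarz inequality along the vertical segment from $x$ to $F^+$ gives $f(x)^2\le L\,\mathcal D(f)$. Thus

$$\mathbb E[\varphi_x^2]\le L+h^2/4\le2L\qquad\text{for }x\in G_0.\tag{2.4}$$

Finally, we set $A(f)=\{y\in U;\ f(y)>h\}$ and $A=A(\varphi)$.

PROPOSITION 2.2.

$$\mathbb P[A\text{ blocks}]\le\exp\Big\{-\frac{h^2n}{4L}\Big\}.\tag{2.5}$$

PROOF. We will map the blocking configurations injectively into $\Omega_{3h/2}$ without increasing their energy. Let $K(f)$ be the set of vertices that can be reached from $F^+$ by a path in $\overline U\setminus A(f)$. Then $A(f)$ blocks exactly when $K(f)\cap F^-=\varnothing$.

Fix a possible value $K$ of $K(f)$ with $K\cap F^-=\varnothing$. Let $\partial K$ be the set of vertices of $\overline U\setminus K$ that have a neighbor in $K$. If $K(f)=K$, then $\partial K\subseteq A(f)\subseteq U$, and changing $f$ outside $K\cup\partial K$ does not change $K(f)$.

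Let $p$ be the function on $\overline U$ that equals $0$ on $K\cup\partial K$, equals $1$ on $F^-$, and satisfies $\Delta p=0$ at all other vertices. By the maximum principle $p\ge0$, so $\Delta p\ge0$ on $\partial K$. Also $\Delta p=0$ on $K$, since $p$ vanishes on $K$ and at all its neighbors. Thus $\Delta p$ is supported on $\partial K\cup F^-$.

Take $f\in\Omega_{h/2}$ with $K(f)=K$. The function $f'=f+\frac h2p-h$ is positive on $\partial K$ and vanishes on $F^-$. By (2.2),
$$\mathcal D(f+hp)-\mathcal D(f)=2h\,\mathcal D(p,f')=-2h\sum_{y\in\partial K}f'(y)\,\Delta p(y)\le0.$$
The translation $f\mapsto f+hp$ preserves Lebesgue measure and sends $\{f\in\Omega_{h/2};\ K(f)=K\}$ into $\{f\in\Omega_{3h/2};\ K(f)=K\}$. The latter sets are disjoint for different $K$. Summing over $K$, we obtain

$$\int_{\Omega_{h/2}}1\{A(f)\text{ blocks}\}\,e^{-\mathcal D(f)/2}\,df\le\int_{\Omega_{3h/2}}e^{-\mathcal D(f)/2}\,df.\tag{2.6}$$

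To compute the right-hand side, let $\ell(g,u)=(L-u)/(2L)$ for $(g,u)\in\overline U$. The translation by $h\ell$ maps $\Omega_{h/2}$ onto $\Omega_{3h/2}$. One has $\mathcal D(\ell)=n/(2L)$. For $f\in\Omega_{h/2}$ one also has $\mathcal D(f,\ell)=0$, since the increments of $f$ along each vertical line add up to zero. The right-hand side of (2.6) is therefore $e^{-h^2n/(4L)}\int_{\Omega_{h/2}}e^{-\mathcal D(f)/2}\,df$, and (2.5) follows. $\square$

**3. The lower bound.** We now compare the range of the walk with the level set $A$. The comparison is Proposition 3.1, and the lower bound, Theorem 3.2, follows by choosing $h$ and $L$. We keep the notation of Section 2.

PROPOSITION 3.1. *For $x\in U$,*

$$\frac h2\,P_x[X_{[0,T-1]}\text{ blocks}]\le\mathbb E[\varphi_x;\ A\text{ blocks}]+\eta|U|.\tag{3.1}$$

PROOF. For $y\in\overline U$ and $S\subseteq U$, define the deterministic quantity
$$w(y,S)=\mathbb E[\varphi_y;\ S\cup A\text{ blocks}].$$
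It has the following three properties:

$$w(y,S)=\frac1{\deg(y)}\sum_{z\sim y}w(z,S)\qquad\text{for }y\in S,\tag{3.2}$$

$$w(y,S\cup\{y\})\le w(y,S)+\eta\qquad\text{for }y\in U\setminus S,\tag{3.3}$$

$$w(y,S)\ge\frac h2\,1\{S\text{ blocks}\}\qquad\text{for }y\in F^+\cup F^-.\tag{3.4}$$

Indeed, if $y\in S$, the set $S\cup A$ is determined by $(\varphi_z)_{z\ne y}$, so (3.2) follows from (2.3).

For (3.3), write $S'=S\cup(A\setminus\{y\})$, and let $\mathcal B$ be the event that $S'\cup\{y\}$ blocks but $S'$ does not. Adding $y$ to $S$ changes $S\cup A$ only when $\varphi_y\le h$. Since blocking is an increasing property,
$$w(y,S\cup\{y\})-w(y,S)=\mathbb E[\varphi_y;\ \varphi_y\le h,\ \mathcal B].$$
The event $\mathcal B$ is determined by $(\varphi_z)_{z\ne y}$. Conditioning on these variables and using (2.3) and Lemma 2.1, we bound the right-hand side by $\eta$.

Property (3.4) holds because $\varphi=h/2$ on the faces.

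Now let $S_k=X_{[0,k]}\cap U$ and, for $k\le T$,
$$M_k=w(X_k,S_k)-\eta|S_k|.$$
For $k<T$ we have
$$M_{k+1}\le w(X_{k+1},S_k)-\eta|S_k|.$$
This is an equality if $S_{k+1}=S_k$, and it follows from (3.3) otherwise. Since $X_k\in S_k$, (3.2) shows that the conditional expectation of the right-hand side, given $X_0,\dots,X_k$, is $M_k$. Hence $(M_{k\wedge T})_{k\ge0}$ is a supermartingale. It takes finitely many values and $T$ is almost surely finite, so $E_x[M_T]\le M_0$.

By (3.3), $M_0\le w(x,\varnothing)=\mathbb E[\varphi_x;\ A\text{ blocks}]$. By (3.4), $M_T\ge\frac h2\,1\{X_{[0,T-1]}\text{ blocks}\}-\eta|U|$. This proves (3.1). $\square$

THEOREM 3.2. *For $x\in G_0$ and $t\ge1$,*

$$P_x[\mathcal T_G\le t]\le c\,\frac{t(\log n)^4}{n^2}+\frac cn.\tag{3.5}$$

PROOF. If $\mathcal T_G\le t$, then either $T\le t$ or $X_{[0,T-1]}$ blocks. The second martingale in (1.4) gives $L^2P_x[T\le t]\le E_x[Z_{T\wedge[t]}^2]\le t$. To bound the probability of blocking, we apply the Cauchy–Schwarz inequality in (3.1), and use (2.1), (2.5) and $|U|\le2nL$. We find

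$$P_x[\mathcal T_G\le t]\le\frac t{L^2}+\frac2h\,\mathbb E[\varphi_x^2]^{1/2}\,e^{-h^2n/(8L)}+4nL\,e^{-c_0/h^2}.\tag{3.6}$$

We choose

$$h^2=\frac{c_0}{3\log n},\qquad L=\Big[\frac{h^2n}{16\log n}\Big].\tag{3.7}$$

Then $h\le1/(4d)$ and $L\le n$. Since (3.5) is trivial for bounded $n$, we may assume that $n$ is large enough for $L\ge1$. The first term in (3.6) is then at most $ct(\log n)^4/n^2$. By (2.4), the second is at most $c(n\log n)^{1/2}n^{-2}\le c/n$. The third is at most $4n^2\cdot n^{-3}$. This proves (3.5), and with Theorem 1.3 it completes the proof of (0.2). $\square$

REMARK 3.3. In the lower bound of (0.2), the exponent $4+\varepsilon$ can be replaced by $2+\varepsilon$. Suppose that $L\le n$, and let $f$ vanish outside $U$. The vertical segments above the points of $G_0$ are disjoint, so $\sum_{y\in G_0}f(y)^2\le L\,\mathcal D(f)$. Hence some $y\in G_0$ has $f(y)^2\le\mathcal D(f)$. For $x\in G_0$, the Dirichlet principle gives $(f(x)-f(y))^2\le R(x,y)\mathcal D(f)$, so Lemma 1.1 improves (2.4) to $\mathbb E[\varphi_x^2]\le c\log n$. Now keep $h$ as in (3.7), and take $L=[n(\log n)^{-1-\varepsilon/4}]$ and $t=n^2(\log n)^{-2-\varepsilon}$. All three terms in (3.6) tend to zero.
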